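# Canonical thresholds and the dimension of Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be an isolated singular point of a complex surface $X$ in a smooth threefold, and let $c$ be its canonical threshold. We prove that the subschemes of $X$ of length $n$ supported at $x$ form a family of dimension $n/c+O(\sqrt n)$. This gives the growth of the dimension of the Hilbert schemes of points of every normal surface with hypersurface singularities.

The proof replaces ideals by square matrices of relations and estimates how often a determinant lies in a given ideal. The same method shows that, in three or more variables, Iarrobino's Grassmannian has exactly the largest dimension among all families of ideals containing a given power of the maximal ideal.

*Keywords.* Hilbert scheme of points, canonical threshold, surface singularity, determinantal curve.

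*Mathematics Subject Classification.* Primary 14C05. Secondary 14B05, 14E30, 14M12.

## Introduction

This note determines how fast the Hilbert schemes of points of a normal surface in three-space grow. Let $x$ be an isolated singular point of a surface $X$ in a smooth threefold, and let $\operatorname{Hilb}^n(X,x)$ parametrize the subschemes of $X$ of length $n$ supported at $x$. We prove (Theorem 7.1) that
$$\dim\operatorname{Hilb}^n(X,x)=\frac nc+O(\sqrt n),$$
where $c$ is the canonical threshold of $X$ at $x$. An invariant from the birational geometry of threefolds can thus be read off from the finite subschemes of the surface. The formula is a counterpart of Mustață's theorem [M] that the dimensions of jet schemes compute the log canonical threshold. It follows that $\operatorname{Hilb}^n(X)$ has dimension $2n+o(n)$ if and only if the thresholds of all the singular points are at least $1/2$.

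At a smooth point the dimension is $n-1$ (see [B]), and surfaces with rational double points have irreducible Hilbert schemes (see [Z] and [CGGS]). At a point of multiplicity $e$, a projection to the plane and the results of [EL] give the upper bound $en-1$. Iarrobino's construction [I] gives families of dimension about $en/2$. Dimension counts were used in [MP] to obtain reducible Hilbert schemes of cones, and in [GL] for hypersurfaces with $e\geq5$. The smaller multiplicities are left open in [GL] (see also [J], Problem XII). Our formula locates the slope between $e/2$ and $e$, and shows that the multiplicity does not determine it. For example, the triple points $x^3+y^q+z^{3q}$, with $q\geq 3$, have slope $3q/(q+3)$.

Our method also gives an exact result for affine space. Let $s$ be the number of monomials of degree $r$ in $d$ variables. Following Iarrobino, Gustavsen, Laksov and Skjelnes ([GLS], §9) describe the ideals between $\mathfrak m^{r+1}$ and $\mathfrak m^r$, which form a family of dimension $\lfloor s^2/4\rfloor$. Briançon and Iarrobino [BI] showed that these families give the right order of magnitude for the dimension of the Hilbert scheme. We prove that for all $d\geq3$ and all $r$, no family of ideals containing $\mathfrak m^{r+1}$ has larger dimension (Theorem 4.1).

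Two ideas carry the proofs. The first is to describe an ideal by $t$ generators of its inverse system together with a $t\times t$-matrix of relations among them. The choice of generators and the conditions on the matrix cancel in the dimension count, as they do in the theory of cokernels of random matrices (see [FW]). The second is that $t-1$ columns of such a matrix define a Cohen–Macaulay space curve. The Euler characteristic of the normal sheaf of this curve depends only on its degree. We can therefore compare the curve with its normalization, and count conditions by discrepancies as is done for arcs in [ELM].

We do not determine the error term, and we do not treat non-isolated singularities. The ground field is $\mathbb C$. In Sections 1–5 it may be any algebraically closed field $k$ of characteristic zero, and we use this freedom in 5.3. Length is denoted by $\ell$, and the constants implied by $O$ depend only on the singularities and on the chosen weights.

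## 1. Ideals and square matrices

In this section we relate the ideals of a finite algebra to the cokernels of square matrices over that algebra.

**1.1 Notation.** Let $B$ be a finite local $k$-algebra with maximal ideal $\mathfrak m$. We write $\operatorname{Hilb}^n(B)$ for the scheme of ideals of colength $n$, and $\operatorname{Hilb}(B)$ for the union over all $n$. Let $B^\vee=\operatorname{Hom}_k(B,k)$, and let $M_t(B)$ be the space of $t\times t$-matrices.

For a row $\lambda=(\lambda_1,\dots,\lambda_t)$ of elements of $B^\vee$, let $I(\lambda)$ be their common annihilator. By duality the $\lambda_i$ generate the module $I(\lambda)^\perp$, whose dimension is the colength of $I(\lambda)$.

For $\Phi\in M_t(B)$ the equation $\lambda\Phi=0$ says that the columns of $\Phi$ are relations among the $\lambda_i$. It also says that $\lambda$, viewed as a linear form on $B^t$, factors through $\operatorname{coker}\Phi$.

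**1.2 Lemma.** *Let $V\subseteq\operatorname{Hilb}^n(B)$ be irreducible and locally closed, and let*
$$W_t(V)=\{(\lambda,\Phi): I(\lambda)\in V,\ \lambda\Phi=0\}.$$
*If $W_t(V)$ is not empty, it is irreducible of dimension $\dim V+\dim M_t(B)$. For every $u\in\mathfrak m$ the set $W_n(V)$ contains a pair with $\Phi=u^n\operatorname{id}$.*

*Proof.* The pairs $(I,\lambda)$ such that $\lambda$ generates $I^\perp$ form an open subset of a vector bundle of rank $tn$ over $V$. This subset is not empty when $t=n$. For such a pair, the relations form a subspace of codimension $n$ in $B^t$. Hence the matrices $\Phi$ form a vector bundle of rank $\dim M_t(B)-tn$. The last assertion holds because an ideal of colength $n$ contains $\mathfrak m^n$. ∎

**1.3 Corollary.** *Let $Y\subseteq M_t(B)$ be an irreducible constructible set on which $\ell(\operatorname{coker}\Phi)\geq\mu$. Then $\dim\operatorname{Hilb}(B)\geq\mu-\operatorname{codim}Y$.*

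*Proof.* The pairs $(\lambda,\Phi)$ with $\Phi\in Y$ and $\lambda\Phi=0$ form a set of dimension at least $\dim Y+\mu$. This set is covered by finitely many of the sets $W_t(V)$. ∎

## 2. Determinantal curves meeting a surface

Here we bound from below the number of conditions that a determinantal space curve must satisfy in order to meet a surface with a given multiplicity.

**2.1 The canonical threshold.** Let $(S,\mathfrak m)$ be the local ring of $\mathbb A^3$ at the origin. Let $X$ be the surface defined by a polynomial $f\in\mathfrak m^2$ with an isolated singularity at the origin, and let $R=S/(f)$. By finite determinacy, every isolated two-dimensional hypersurface singularity has this form after completion.

Choose a projective birational morphism $\pi:Y\to\mathbb A^3$ from a smooth variety that is an isomorphism outside the origin and factors through the blow-up of the origin. Let $E_1,\dots,E_l$ be the exceptional divisors and $E_0$ the strict transform of $X$. We choose $\pi$ such that $D=\sum_{i\geq0}E_i$ has simple normal crossings along $\pi^{-1}(0)$. Write
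$$K_{Y/\mathbb A^3}=\sum_{i\geq1}\alpha_iE_i,\qquad \pi^*X=E_0+\sum_{i\geq1}\beta_iE_i .$$
The *canonical threshold* is $c=\min_{i\geq 1}\alpha_i/\beta_i$. It is the largest number for which the pair $(\mathbb A^3,cX)$ is canonical near the origin, and it depends only on the completion of $R$. The blow-up of the origin gives $c\leq2/\operatorname{ord}f\leq1$.

**2.2 Notation.** For a $t\times(t-1)$-matrix $\Psi$ we denote by $J(\Psi)$ the ideal of maximal minors. When $t=1$ this is the unit ideal. If a set of matrices over $S$ is defined by a constructible condition over a finite quotient of $S$, its *codimension* is computed over that quotient. The choice of quotient does not matter.

**2.3 Lemma.** *Let $\Gamma\subset\mathbb P^3$ be a Cohen–Macaulay curve with ideal sheaf $\mathcal J$ and normal sheaf $\mathcal N=\mathcal Hom(\mathcal J,\mathcal O_\Gamma)$. Then $\chi(\mathcal N)=4\deg\Gamma$.*

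*Proof.* We recall the standard argument. Locally $\mathcal J$ has projective dimension at most one, and $\mathcal Hom(\mathcal J,\mathcal J)=\mathcal Hom(\mathcal J,\mathcal O)=\mathcal O$. The sheaf $\mathcal Ext^1(\mathcal J,\mathcal O)$ is annihilated by $\mathcal J$, so it maps isomorphically to $\mathcal Ext^1(\mathcal J,\mathcal O_\Gamma)$. Hence $\mathcal Ext^1(\mathcal J,\mathcal J)=\mathcal N$. Riemann–Roch now gives
$$1-\chi(\mathcal N)=\chi(\mathcal J,\mathcal J)=\int(1-2[\Gamma])\operatorname{td}(\mathbb P^3)=1-4\deg\Gamma.\qquad∎$$

**2.4 Proposition.** *For all $t\geq 1$ and $w\geq0$, the $t\times(t-1)$-matrices $\Psi$ over $S$ with $\ell(R/J(\Psi)R)\geq w$ form a set of codimension at least $cw$.*

*Proof.* We may assume that $t\geq2$ and $w\geq1$. By Nakayama's lemma the condition is equivalent to $\ell\big(R/(J(\Psi)+\mathfrak m^w)R\big)\geq w$. It is therefore a closed condition on $\Psi$ modulo $\mathfrak m^w$.

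Let $M$ be the space of $t\times(t-1)$-matrices of polynomials of degree at most $w$, and let $T$ be an irreducible component of our locus in $M$. Then $T$ is stable under translation by the subspace $M'$ of matrices of forms of degree $w$. Let $K$ be an algebraic closure of $k(T)$, and let $\Psi\in M\otimes_kK$ be the generic point of $T$.

*The generic curve.* View the entries of $\Psi$ as sections of $\mathcal O(w)$ on $\mathbb P^3_K$, and let $\Gamma$ be the scheme defined by the maximal minors $\Delta_1,\dots,\Delta_t$. Forms of degree $w$ in the three affine coordinates generate $\mathcal O(w)$ away from the origin. Among $t\times(t-1)$-matrices, those of corank one form a smooth locus of codimension $2$, and those of larger corank have codimension at least $6$.

Since $T$ is stable under $M'$, generic smoothness shows that $\Gamma$ is a smooth curve away from the origin. For the same reason no component of $\Gamma$ lies in $X$. By the Hilbert–Burch theorem $\Gamma$ is Cohen–Macaulay, and hence reduced. It passes through the origin because $w\geq1$.

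*A second normal sheaf.* Let $\nu:C\to\Gamma$ be the normalization, and let $P$ be the reduced preimage of the origin. Near $P$ the map $\nu$ lifts to a map $\gamma$ to $Y$. Let $\mathcal E\subseteq\nu^*T_{\mathbb P^3}$ be the subsheaf that is equal to $\nu^*T_{\mathbb P^3}$ outside $P$ and to $\gamma^*T_Y(-\log D)$ at the points of $P$.

For $p\in P$ let $e_i=\operatorname{ord}_p\gamma^*E_i$. At least one of $e_1,\dots,e_l$ is positive. Comparing a volume form on $\mathbb A^3$ with a logarithmic volume form on $Y$, we see that $\mathcal E$ has colength
$$A_p=e_0+\sum_{i\geq1}(\alpha_i+1)e_i$$
at $p$. Since $c\leq1$ and $\alpha_i\geq c\beta_i$, we have
$$A_p-1\geq e_0+\sum_{i\geq1}\alpha_ie_i\geq c\operatorname{ord}_pf.$$
Moreover $\sum_p\operatorname{ord}_pf=\ell(\mathcal O_{\Gamma,0}/(f))\geq w$.

The sheaf $T_C(-P)$ is a subbundle of $\mathcal E$. Outside $P$ this holds because $\Gamma$ is smooth. At $p\in P$, let $\tau$ be a local parameter and $u_i$ a local equation of a divisor $E_i$ with $e_i>0$. Then $\tau\,d/d\tau$ is a logarithmic vector field along $\gamma$, and its value on $du_i/u_i$ is a unit with constant term $e_i$.

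Let $\mathcal N'=\nu_*(\mathcal E/T_C(-P))$. We have $\chi(\nu^*T_{\mathbb P^3})=4\deg\Gamma+3\chi(\mathcal O_C)$ and $\chi(T_C)=3\chi(\mathcal O_C)$. Consequently
$$\chi(\mathcal N')=4\deg\Gamma-\sum_{p\in P}(A_p-1)\leq4\deg\Gamma-cw.$$
The sheaves $\mathcal N$ and $\mathcal N'$ are torsion free and agree outside the origin. We may thus intersect their stalks at the origin inside the space of rational sections. Lemma 2.3 gives
$$\ell\big(\mathcal N_0/(\mathcal N_0\cap\mathcal N'_0)\big)\geq\chi(\mathcal N)-\chi(\mathcal N')\geq cw.\tag{2.4.1}$$

*The tangent space of $T$.* For a $t\times(t-1)$-matrix $\Psi'$ over the local ring of $\mathbb A^3_K$ at the origin, let $\theta(\Psi')\in\mathcal N_0$ be the first order deformation given by the minors of $\Psi+\varepsilon\Psi'$. The map $\theta$ is linear over this local ring. It is surjective, because every deformation of a Cohen–Macaulay subscheme of codimension two comes locally from a deformation of its Hilbert–Burch matrix (see [E]).

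The tangent space of $T$ at $\Psi$ consists of the matrices $\partial\Psi$, where $\partial$ runs through the $k$-derivations of $K$. We claim that $\theta(\partial\Psi)\in\mathcal N'_0$.

Fix $p\in P$, identify the completed local ring of $C$ at $p$ with $K[[\tau]]$, and let $\partial$ act on the coefficients. The map $\varphi\mapsto\partial(\gamma^*\varphi)$, on functions on $Y$ defined over $k$, is a formal vector field $\partial\gamma$ along $\gamma$. It is logarithmic, since $\gamma^*u_i$ is $\tau^{e_i}$ times a unit and $\partial\tau=0$. Applying $\partial$ to the identities $\Delta_j(\nu(\tau))=0$ we obtain
$$(\partial\Delta_j)(\nu(\tau))=-d\Delta_j(\partial\gamma).$$
Thus $\theta(\partial\Psi)$ is at $p$ the class of the formal section $-\partial\gamma$ of $\mathcal E$. This proves the claim.

The tangent space contains $M'\otimes_kK$. By linearity, $\theta$ therefore maps every matrix with entries in $\mathfrak m^w$ into $\mathcal N'_0$. It follows that $\theta$ induces a surjection
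$$M\otimes_kK\to\mathcal N_0/(\mathcal N_0\cap\mathcal N'_0)$$
that vanishes on the tangent space of $T$. By (2.4.1) the codimension of $T$ is at least $cw$. ∎

## 3. Determinants lying in a given ideal

We now add a last column to the matrices of Section 2. The resulting bounds are independent of the size of the matrices.

**3.1 Proposition.** *Let $\mathfrak b\subseteq R$ be any ideal of finite colength. The $t\times t$-matrices over $R$ with determinant in $\mathfrak b$ form a set of codimension at least $c\,\ell(R/\mathfrak b)$.*

*Proof.* Let $B=R/\mathfrak b$. Stratify the matrices $\Psi$ formed by the first $t-1$ columns according to $w=\ell(B/J(\Psi)B)$. By Proposition 2.4 the stratum belonging to $w$ has codimension at least $cw$. For $\Psi$ in this stratum, the determinant is a linear function of the last column with image $J(\Psi)B$. Its vanishing imposes $\ell(B)-w$ further conditions. Finally $cw+\ell(B)-w\geq c\,\ell(B)$, since $c\leq1$ and $w\leq\ell(B)$. ∎

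**3.2 Proposition.** *Let $d\geq3$ and $\sigma\geq1$. The $t\times t$-matrices over $k[[x_1,\dots,x_d]]$ whose determinant has order at least $\sigma$ form a set of codimension at least $\sigma^2$.*

*Proof.* The case $\sigma=1$ is clear, so let $\sigma\geq2$. Modulo $\mathfrak m^\sigma$ our set is a closed cone. Each of its components thus meets the linear subspace of matrices involving only $x_1,x_2,x_3$, and intersecting with this subspace does not increase the codimension. Hence we may assume that $d=3$.

Let $f$ be a nondegenerate quadratic form, so that $c=1$. With $\Psi$ as in the previous proof, put $A=S/(J(\Psi)+\mathfrak m^\sigma)$ and stratify according to $w=\ell(A/fA)$. By Proposition 2.4 the stratum has codimension at least $w$.

The image of $\mathfrak m^{\sigma-2}$ in $A$ lies in the kernel of multiplication by $f$, so its length is at most $w$. Since $\ell(\mathfrak m^{\sigma-2}/\mathfrak m^\sigma)=\sigma^2$, the image of $J(\Psi)$ in $S/\mathfrak m^\sigma$ has length at least $\sigma^2-w$. The last column must therefore satisfy at least $\sigma^2-w$ conditions. ∎

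## 4. The Hilbert scheme of a fat point

As a first application we find the exact dimension of the scheme of all ideals in a truncated polynomial ring. The argument is a model for the one in Section 5.

**4.1 Theorem.** *Let $d\geq3$ and $r\geq0$. Let $A=k[[x_1,\dots,x_d]]$ and $s=\binom{r+d-1}{d-1}$. Then*
$$\dim\operatorname{Hilb}(A/\mathfrak m^{r+1})=\lfloor s^2/4\rfloor.$$

*Proof.* Every subspace of $\mathfrak m^r/\mathfrak m^{r+1}$ is an ideal, and those of dimension $\lfloor s/2\rfloor$ form a Grassmannian of dimension $\lfloor s^2/4\rfloor$.

Conversely, let $V$ be a component of $\operatorname{Hilb}^n(A/\mathfrak m^{r+1})$ with $n\geq1$. We regard $V$ as a subset of $\operatorname{Hilb}^n(B)$, where $B=A/\mathfrak m^L$ and $L>\max(n^2,r)$. Let $\sigma$ be the least order of $\det\Phi$ on $W_n(V)$. By Lemma 1.2 we have $\sigma\leq n^2<L$, and the order equals $\sigma$ on a dense open subset. By Proposition 3.2 the image of $W_n(V)$ in $M_n(B)$ has codimension at least $\sigma^2$.

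Take $\Phi$ with determinant of order $\sigma$, and let $Q$ be the cokernel of a lifting of $\Phi$ to $A$. After a linear change of coordinates, the determinant still has order $\sigma$ on the $x_d$-axis. Then $Q/(x_1,\dots,x_{d-1})Q$ has length $\sigma$. Hence $Q/\mathfrak m^{r+1}Q$ is generated by $\sigma$ elements over the ring
$$k[x_1,\dots,x_{d-1}]/(x_1,\dots,x_{d-1})^{r+1},$$
which has length $s$. Every $\lambda$ with $(\lambda,\Phi)\in W_n(V)$ is a linear form on $Q/\mathfrak m^{r+1}Q$, so the fiber over $\Phi$ has dimension at most $\sigma s$. Lemma 1.2 gives
$$\dim V\leq\sigma s-\sigma^2\leq\lfloor s^2/4\rfloor.\qquad∎$$

## 5. The upper bound for a surface singularity

In Section 4 the ideals contained a prescribed power of the maximal ideal. On a surface, a general element of the ideal takes over the role of that power, and the estimate becomes a computation with intersection numbers.

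**5.1 Notation.** We keep the notation of 2.1. Let $X'\to\operatorname{Spec}R$ be a resolution. On the $\mathbb Q$-cycles supported on the exceptional locus, the form $\langle Z,Z'\rangle=-Z\cdot Z'$ is positive definite. We write $|Z|$ for the corresponding norm.

Let $\kappa'$ be the exceptional $\mathbb Q$-cycle that has the same intersection numbers with the exceptional curves as $K_{X'}$. Put
$$\chi(Z)=\tfrac12\big(|Z|^2+\langle\kappa',Z\rangle\big).$$
For an effective integral cycle $Z$ this is $\chi(\mathcal O_Z)$, and we let $I_Z=H^0(X',\mathcal O(-Z))\subseteq R$. For a nonzero $h\in R$ we denote by $Z(h)$ the exceptional part of the divisor of $h$.

On the minimal resolution $X_0$ we write $\kappa$ for $\kappa'$. Suppose that $X'$ is obtained from $X_0$ by $r$ blow-ups of points, and let $F_1,\dots,F_r$ be the total transforms of their exceptional curves. The $F_i$ are orthonormal, they are orthogonal to the cycles pulled back from $X_0$, and $\kappa'=\kappa+\sum F_i$. Hence
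$$\chi\Big(Z_0+\sum m_iF_i\Big)=\chi(Z_0)+\sum\tfrac12m_i(m_i+1)\tag{5.1.1}$$
when $Z_0$ is pulled back from $X_0$. For the cycle $Z(h)$, the coefficient $m_i$ is the intersection number of $F_i$ with the strict transform of the divisor of $h$. It is thus a nonnegative integer.

The following consequence of Riemann–Roch is well known (compare [OWY]).

**5.2 Lemma.** *If $Z=Z(h)$ for a nonzero $h\in R$, then $\ell(R/I_Z)\geq\chi(Z)$.*

*Proof.* The cohomology sequence of $0\to\mathcal O(-Z)\to\mathcal O\to\mathcal O_Z\to0$ gives
$$\ell(R/I_Z)=\chi(Z)+h^1(\mathcal O)-h^1(\mathcal O(-Z)).$$
The cokernel of $h:\mathcal O\to\mathcal O(-Z)$ is supported on the strict transform of the divisor of $h$, which is affine. Hence $h^1(\mathcal O(-Z))\leq h^1(\mathcal O)$. ∎

**5.3 Theorem.** *For all $n\geq1$ we have*
$$\dim\operatorname{Hilb}^n(X,0)\leq\frac1c\Big(n+|\kappa|\sqrt{2n}+2|\kappa|^2\Big).$$

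*Proof.* Let $V$ be an irreducible component of $\operatorname{Hilb}^n(X,0)$.

*Fixing the base points.* Let $I$ be the ideal given by the generic point of $V$, over an algebraic closure $K$ of $k(V)$. Starting from $X_0$, blow up the base points of $I$ successively until $I\mathcal O_{X'}=\mathcal O(-Z)$ is invertible. If there are $r$ blow-ups, then
$$Z=Z_0+\sum_{i=1}^rm_iF_i\qquad\text{with all }m_i\geq1.$$
Each center lies on the exceptional locus of the preceding surface, which is a curve. Hence all the centers are defined over an algebraically closed subfield $k'\subseteq K$ of transcendence degree at most $r$ over $k$.

Let $V'$ be the closure of the point $I$ in the Hilbert scheme over $k'$. Then
$$\dim V\leq r+\dim V'.\tag{5.3.1}$$
Neither $c$ nor $\kappa$ changes under the field extension, so we now write $k$ for $k'$.

All ideals of $V'$ are contained in $I_Z$, since this condition is closed. Let $E\subset X'$ be the reduced exceptional curve. An ideal in $I_Z$ generates $\mathcal O(-Z)$ if and only if the sections of $\mathcal O(-Z)|_E$ that it defines have no common zero. This is an open condition, so the general ideal of $V'$ generates $\mathcal O(-Z)$.

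*The incidence variety.* Let $B=R/\mathfrak m^{n^2+1}$. Let $W$ consist of the triples $(\lambda,\Phi,g)$ with $(\lambda,\Phi)\in W_n(V')$ and $g\in I(\lambda)\subseteq B$. By Lemma 1.2 it is irreducible, and
$$\dim W=\dim V'+\dim M_n(B)+\ell(B)-n.$$
We denote liftings of $\Phi$ and $g$ to $R$ by the same letters, and put $h=\det\Phi$.

Let $u$ be a general element of $\mathfrak m$. By Lemma 1.2 we have $h=u^{n^2}$ at some point of $W$. By semicontinuity, on a dense open subset of $W$ the cycle $Z(h)$ is therefore equal to a fixed cycle $\Sigma\leq n^2Z(u)$, independently of the liftings. In particular $h\in I_\Sigma$ there.

Both $\mathfrak mI_Z$ and $\mathfrak mI_\Sigma$ contain $\mathfrak m^{n^2+1}$. Hence $g$ and $h$ define sections of $\mathcal O(-Z)|_E$ and $\mathcal O(-\Sigma)|_E$ that do not depend on the liftings. The section $h$ has finitely many zeros. If $I(\lambda)$ generates $\mathcal O(-Z)$, a general $g\in I(\lambda)$ vanishes at none of them, and on no component of $E$.

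On a dense open subset $W^\circ$ of $W$ we thus have $Z(g)=Z$ and $Z(h)=\Sigma$, and the strict transforms $G$ and $H$ of the divisors of $g$ and $h$ are disjoint. By the projection formula
$$\ell(R/(g,h))=G\cdot(\Sigma+H)=G\cdot\Sigma=\langle Z,\Sigma\rangle.$$

Consider the projection of $W^\circ$ to the pairs $(\Phi,g)$. Each $\lambda$ in a fiber is a linear form on the cokernel of $\Phi$ over the one-dimensional Cohen–Macaulay ring $R/(g)$. This cokernel has length $\ell(R/(g,h))$ (see [Fu], Lemma A.2.6). The fibers therefore have dimension at most $\langle Z,\Sigma\rangle$.

On the image we have $g\in I_Z$ and $\det\Phi\in I_\Sigma$. By Proposition 3.1 the image has codimension at least $\ell(R/I_Z)+c\,\ell(R/I_\Sigma)$ in $M_n(B)\times B$. Consequently
$$\dim V'\leq n-\ell(R/I_Z)-c\,\ell(R/I_\Sigma)+\langle Z,\Sigma\rangle.$$
We have $n\geq\ell(R/I_Z)$ and $c\leq1$. Lemma 5.2 and (5.3.1) now give
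$$\dim V\leq\frac nc+r+\langle Z,\Sigma\rangle-\frac{\chi(Z)}c-c\,\chi(\Sigma).\tag{5.3.2}$$

*The numerical estimate.* Write $\Sigma=\Sigma_0+\sum\sigma_iF_i$, with integers $\sigma_i\geq0$. By (5.1.1), the $i$'th blow-up contributes
$$1+m_i\sigma_i-\frac{m_i(m_i+1)}{2c}-\frac{c\,\sigma_i(\sigma_i+1)}2
=1-\frac{(m_i-c\sigma_i)^2}{2c}-\frac12\Big(\frac{m_i}c+c\sigma_i\Big)$$
to the right side of (5.3.2). This number is not positive. For $\sigma_i=0$ this is seen from the first expression, and for $\sigma_i\geq1$ from the second, as $1/c+c\geq2$.

With $U=c\Sigma_0-Z_0$, the contribution from $X_0$ is
$$-\frac{|U|^2}{2c}-\frac{\langle\kappa,U\rangle}2-\frac{1+c}{2c}\langle\kappa,Z_0\rangle
\leq\frac{c\,|\kappa|^2}8+\frac{|\kappa|\,|Z_0|}c.$$
Finally $n\geq\chi(Z)\geq\chi(Z_0)\geq\frac12|Z_0|(|Z_0|-|\kappa|)$, so that $|Z_0|\leq\sqrt{2n}+|\kappa|$. The theorem follows. ∎

## 6. Families of ideals from weighted blow-ups

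We next construct large families by applying Corollary 1.3 to matrices adapted to a system of weights. The corollary gives only an upper bound for the colength, so we first show that the colength can be raised at small cost.

**6.1 Lemma.** *Let $(R,\mathfrak m)$ be the local ring of a point $x$ on any normal surface $X$. There is a constant $C$ with the following property. If $V\subseteq\operatorname{Hilb}^{n'}(R/\mathfrak m^j)$ is an irreducible subvariety and $n\geq n'$, then*
$$\dim\operatorname{Hilb}^n(X,x)\geq\dim V-Cj.$$

*Proof.* Fix a prime ideal $\mathfrak p$ of height one and a nonzero $u\in\mathfrak p$. Every ideal of $R/\mathfrak p$ is generated by $e$ elements, where $e$ is the multiplicity of $R/\mathfrak p$. Refining the $\mathfrak m$-adic filtration of $R/\mathfrak p$, we obtain ideals $R=J_0\supset J_1\supset\cdots$ with intersection $\mathfrak p$, such that $J_i$ has colength $i$.

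For general $I\in V$, the colength of $I\cap J_i$ starts at $n'$, grows by at most one in each step, and is unbounded. For a suitable $i$, the assignment $I\mapsto I\cap J_i$ is therefore a morphism from a dense open subset of $V$ to $\operatorname{Hilb}^n(X,x)$.

On a fiber of this morphism the ideal $I'=(I\cap\mathfrak p)+\mathfrak m^j$ is constant. The module $I/I'$ is a quotient of $(I+\mathfrak p)/\mathfrak p$. Hence it is generated by $e$ elements of the kernel of $u$ on $R/I'$. This kernel has length
$$\ell(R/(I'+uR))\leq\ell(R/(\mathfrak m^j+uR))=O(j).$$
The fibers thus have dimension $O(j)$. ∎

**6.2 The model matrix.** Let $a\leq b$ be coprime positive integers, and grade $A=k[x,y,z]$ by giving $x,y,z$ the degrees $a,b,1$. Make $Q=k[\tau,z]$ into a graded $A$-module by $x=\tau^a$ and $y=\tau^b$. It is free over $k[x,z]$ with basis $1,\tau,\dots,\tau^{a-1}$. Hence it has a graded resolution
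$$0\to P_1\xrightarrow{\ \varphi\ }P_0\to Q\to0,$$
where $\varphi$ is $y\operatorname{id}$ minus the matrix of multiplication by $\tau^b$. The free modules $P_0$ and $P_1$ have generators of degrees $i$ and $b+i$, respectively, for $0\leq i<a$.

**6.3 Lemma.** *The part of negative degree of $\operatorname{Ext}^1_A(Q,Q)$ has dimension $ab(a+b)/2$.*

*Proof.* The modules $\operatorname{End}_A(Q)$ and $\operatorname{Ext}^1_A(Q,Q)$ are the cohomology of
$$\operatorname{Hom}(P_0,P_1)\to\operatorname{End}(P_0)\oplus\operatorname{End}(P_1)\to\operatorname{Hom}(P_1,P_0)\to 0.$$
Since $Q$ is the normalization of $A/(y^a-x^b)$, we have $\operatorname{End}_A(Q)=Q$. This module vanishes in negative degrees, and so does $\operatorname{Hom}(P_0,P_1)$, because $b\geq a$. The second map of the complex is therefore injective in negative degrees.

Put $T(v)=v(v+1)/2$ for $v\geq0$, and $T(v)=0$ otherwise. As a graded vector space $P_0$ is $k[\tau,z,y]$. Its part of degree less than $v$ thus has dimension $T(v)+T(v-b)+T(v-2b)+\cdots$.

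It follows that the negative part of $\operatorname{Hom}(P_1,P_0)$ has dimension $\sum_i(T(b+i)+T(i))$. The negative parts of $\operatorname{End}(P_0)$ and $\operatorname{End}(P_1)$ each have dimension $\sum_iT(i)$. The difference is
$$\sum_{i=0}^{a-1}\big(T(b+i)-T(i)\big)=\frac{ab(b+1)}2+\frac{ab(a-1)}2=\frac{ab(a+b)}2.\qquad∎$$

**6.4 Proposition.** *Let $x,y,z$ be formal coordinates at the origin of $\mathbb A^3$, with weights $a,b,1$ as in 6.2. Let $f$ be as in 2.1, of weighted order $\delta$. Then*
$$\dim\operatorname{Hilb}^n(X,0)\geq\frac{\delta}{a+b}\,n-O(\sqrt n).$$

*Proof.* We may replace $R$ by its completion. Let $R_j\subseteq R$ be the ideal generated by the monomials of weight at least $j$, and let $H(j)=\ell(R/R_j)$. The associated graded ring is $A$ modulo the initial form of $f$. Its Hilbert series is
$$\frac{1+q+\dots+q^{\delta-1}}{(1-q^a)(1-q^b)}.$$
Since $a$ and $b$ are coprime, we obtain
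$$H(j+1)-H(j)=\frac{\delta j}{ab}+O(1),\qquad H(j)=\frac{\delta j^2}{2ab}+O(j).$$

Let $B=R/R_j$ and $t=am$, where $m$ will be chosen below. Let $L\subseteq M_t(B)$ be the image of the part of nonnegative degree of $\operatorname{Hom}(P_1^m,P_0^m)$. Every $\Phi\in L$ induces a map
$$\bigoplus_{i=0}^{a-1}(R/R_{j-b-i})^m\to\bigoplus_{i=0}^{a-1}(R/R_{j-i})^m,$$
whose cokernel is a quotient of $\operatorname{coker}\Phi$. Hence
$$\ell(\operatorname{coker}\Phi)\geq m\sum_{i=0}^{a-1}\big(H(j-i)-H(j-b-i)\big)=m\delta j+O(m).$$
The same bound holds on the image $Y$ of the multiplication map
$$GL_t(B)\times L\times GL_t(B)\to M_t(B).$$
The cokernel of the differential of this map at $(1,\varphi^{\oplus m},1)$ is a quotient of the negative part of $\operatorname{Ext}^1_A(Q^m,Q^m)$. By Lemma 6.3, the codimension of $Y$ is therefore at most $m^2ab(a+b)/2$.

Take $m=\lceil\delta j/(ab(a+b))\rceil$. Corollary 1.3 gives
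$$\dim\operatorname{Hilb}(B)\geq m\delta j-\frac{m^2ab(a+b)}2-O(m)=\frac{\delta}{a+b}H(j)-O(j).$$
Given $n$, let $j$ be the largest integer with $H(j)\leq n$. Then $j=O(\sqrt n)$ and $H(j)=n-O(\sqrt n)$. The ideals of $B$ have colength at most $n$, and $R_j\supseteq\mathfrak m^j$. The proposition follows from Lemma 6.1. ∎

## 7. The Hilbert schemes of a normal surface

The bounds of Sections 5 and 6 agree to leading order by Kawakita's classification of divisorial contractions. We record the resulting formula and some of its consequences.

**7.1 Theorem.** *Let $x$ be an isolated singular point of a surface $X$ in a smooth complex threefold, and let $c$ be its canonical threshold. Then*
$$\dim\operatorname{Hilb}^n(X,x)=\frac nc+O(\sqrt n).$$

*Proof.* The upper bound is Theorem 5.3. For the lower bound it suffices, by Proposition 6.4, to find coordinates and weights $a,b,1$ with $c=(a+b)/\delta$.

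If $c=1$, then $f$ has order $2$, and we take $a=b=1$.

If $c<1$, the threshold is computed by the exceptional divisor of an extremal divisorial contraction from a terminal threefold. The center is $x$, since $X$ is smooth at the nearby points. By Kawakita's theorem [K], such a contraction is, in suitable coordinates, the weighted blow-up with weights $a,b,1$, where $a$ and $b$ are coprime. (See [S] for these two facts in the present setting.) The exceptional divisor has discrepancy $a+b$, and $f$ vanishes along it to order $\delta$. Hence $c=(a+b)/\delta$. ∎

**7.2 Corollary.** *Let $X$ be a singular normal quasi-projective surface with only hypersurface singularities, and let $c$ be the least of their canonical thresholds. Then*
$$\dim\operatorname{Hilb}^n(X)=\max(2,1/c)\,n+O(\sqrt n).$$
*If $c>1/2$, the difference $\dim\operatorname{Hilb}^n(X)-2n$ is bounded.*

*Proof.* Let $x_1,\dots,x_r$ be the singular points. Consider the subschemes that have length $n_i$ at $x_i$ and length $n_0$ on the smooth locus. By Fogarty's theorem [F] they form a set of dimension
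$$2n_0+\sum_i\dim\operatorname{Hilb}^{n_i}(X,x_i).$$
Take the maximum over all decompositions $n=n_0+\dots+n_r$, and apply Theorem 7.1. When $c>1/2$, each difference $\dim\operatorname{Hilb}^{n_i}(X,x_i)-2n_i$ is bounded above. ∎

**7.3 Corollary.** *Let $x$ be a singular point of a normal surface $X$, of any embedding dimension. If $x$ is a rational double point, then $\dim\operatorname{Hilb}^n(X,x)\leq n$ for all $n$. Otherwise*
$$\dim\operatorname{Hilb}^n(X,x)\geq\tfrac65\,n-O(\sqrt n).$$

*Proof.* Let $e$ be the multiplicity. Suppose that $e\geq3$. The subspaces of $\mathfrak m^j/\mathfrak m^{j+1}$ of middle dimension give a family of dimension $e^2j^2/4+O(j)$ of ideals of colength $ej^2/2+O(j)$. By Lemma 6.1 we obtain the lower bound $en/2-O(\sqrt n)$.

If $e=2$, the point is a hypersurface singularity. By adjunction and inversion of adjunction (see [KM], Chapter 5), we have $c=1$ exactly when $x$ is a rational double point. In that case $\kappa=0$, and Theorem 5.3 gives the bound $n$. Otherwise $c\leq5/6$, since by [P] no three-dimensional canonical threshold lies strictly between $5/6$ and $1$. We conclude by Theorem 7.1. ∎

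**7.4 Examples.** For the cone over a smooth plane curve of degree $e\geq2$, one blow-up gives $c=2/e$. The dimension of $\operatorname{Hilb}^n(X,0)$ is thus $en/2+O(\sqrt n)$.

For $x^p+y^q+z^r$, with $p,q\geq2$ and $r\geq\operatorname{lcm}(p,q)$, we have $c=1/p+1/q$ (see [S]). Hence
$$\dim\operatorname{Hilb}^n(X,0)=\frac{pq}{p+q}\,n+O(\sqrt n).$$
The singularity $x^2+y^3+z^6$ shows that the constant $6/5$ in Corollary 7.3 cannot be improved. For $p=e$ and $q\geq e$, the slopes start at $e/2$ and tend to $e$. In particular, for the triple points $x^3+y^q+z^{3q}$ with $q\geq3$, the Hilbert scheme $\operatorname{Hilb}^n(X)$ has dimension $2n+o(n)$ exactly when $q\leq6$.
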